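# Level repulsion for a point scatterer on almost every three-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every flat three-dimensional torus and every fixed point scatterer on it, the new eigenvalues repel linearly. The proportion of normalized gaps of size at most $\varepsilon$ is $\frac{\pi\sqrt3}{4}\varepsilon^2+O(\varepsilon^{2+1/12})$, the law predicted by Bogomolny, Gerland and Schmit. The main step is a new case of the Berry–Tabor conjecture: the Laplace spectrum of almost every flat three-torus has Poissonian correlations of orders two, three and four.

## 1. Introduction

The Laplace eigenvalues of a flat three-torus are the values $Q(\xi)$, $\xi\in\mathbb Z^3$, of a positive definite quadratic form. "Almost every" refers to Lebesgue measure on the six coefficients of $Q$. For almost every $Q$, the distinct positive values $E_1<E_2<\cdots$ all have multiplicity two.

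A point scatterer at $o$ is a nontrivial self-adjoint extension of $-\Delta$ restricted to functions vanishing near $o$. It leaves the eigenfunctions that are odd about $o$ unchanged. Its other, *new*, eigenvalues are the solutions of

$$\sum_{\xi\in\mathbb Z^3}\Big(\frac1{Q(\xi)-\lambda}-\frac{Q(\xi)}{Q(\xi)^2+1}\Big)=\gamma,\tag{1}$$

where $\gamma\in\mathbb R$ labels the extension [Y, RU]. There is exactly one solution $\lambda_j$ in each interval $(E_{j-1},E_j)$, where $E_0=0$. We normalize the mean spacing to one by setting

$$\mathcal U(E)=\frac{2\pi E^{3/2}}{3\sqrt{\det Q}},\qquad x_j=\mathcal U(E_j),\qquad y_j=\mathcal U(\lambda_j).$$

**Theorem 1.** *There is an absolute constant $C$ such that, for almost every $Q$, every $\gamma\in\mathbb R$ and every $0<\varepsilon\le1$,*

$$\limsup_{N\to\infty}\Big|\frac1N\#\{j\le N:\ y_{j+1}-y_j\le\varepsilon\}-\frac{\pi\sqrt3}{4}\,\varepsilon^2\Big|\le C\varepsilon^{25/12}.$$

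**Theorem 2.** *For almost every $Q$, for $k=2,3,4$, and for every bounded Jordan measurable $\mathcal A\subset\mathbb R^{k-1}$,*

$$\lim_{T\to\infty}\frac1T\#\{j_1,\dots,j_k\text{ distinct}:\ x_{j_1}\le T,\ (x_{j_i}-x_{j_1})_{i=2}^k\in\mathcal A\}=\operatorname{vol}\mathcal A.$$

For comparison, the proportion of gaps below $\varepsilon$ is asymptotic to $\varepsilon$ for a Poisson process and to $\pi^2\varepsilon^2/12$ for the Gaussian orthogonal ensemble. Theorem 1 shows that the generic point scatterer follows neither law.

### Previous results

Šeba [Se] introduced the point scatterer as a model of quantum chaos without classical chaos, and observed level repulsion numerically. Bogomolny, Gerland and Schmit [BGS] replaced the unperturbed levels by independent random variables. They obtained the small-gap density $\frac{\pi\sqrt3}2s$ and explained it by clusters of three levels.

Rudnick and Ueberschär [RU] proved that in dimension two a fixed scatterer does not change the gap distribution. In dimension three they computed the mean displacement of the levels. Repulsion was proved for the cubic torus by Kurlberg [Ku], and Lutsko [L] found the limiting gap law there, with small-gap mass of order $\varepsilon^5$. These two results rest on the arithmetic of sums of three squares, whose distinct values are already separated. To my knowledge, no repulsion of any order was known for a generic torus.

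On the Berry–Tabor conjecture [BT], Poissonian pair correlation is known for almost all two-tori [Sa] and for Diophantine two-tori [EMM]. It is also known for almost all [BL] and for suitably Diophantine [KMW] rectangular three-tori. VanderKam [V] proved Poissonian $k$-level correlations for almost all tori of dimension $d\ge2k$, which for $k=4$ requires $d\ge8$. In dimension two, the triple correlation is known only on average over the torus [ABR].

We do not prove that the full gap distribution exists, and our method gives no explicit torus.

### Method

A cluster of four levels imposes three linear conditions on $Q$. The usual variance argument would impose six, but $Q$ has only five parameters up to scaling.

We instead group triples of lattice vectors by direction and size. For each group we average over perturbations of $Q$ that leave its levels almost fixed. This decorrelates the fourth levels, unless the fourth vectors are also nearly parallel. That case is controlled by counting lattice points near a curved hypersurface in $\mathbb R^{12}$. Sections 2–5 carry this out. Section 6 deduces Theorem 1 from Theorem 2 by a deterministic argument.

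### Classical inputs

Besides stationary phase, we use the following.

* **Siegel–Rogers** [R]. For a random unimodular lattice in $\mathbb R^3$ and a Schwartz function $f$, the sum $\sum_{v\ne0}f(v)$ has mean $\int f$ and variance $O(\int|f|^2)$.
* **Van der Corput** (see [H]). There are $O(R^{2/3})$ integer points within $O(R^{-1/3})$ of a plane ellipse with semi-axes $\asymp R$.
* **Katznelson** [Ka]. There are $O(X^6\log X)$ singular integer $3\times3$ matrices of norm at most $X$, for $X\ge2$.
* **Blichfeldt's inequality.** A symmetric convex body in $\mathbb R^3$ containing three independent integer vectors contains $O(\text{volume})$ integer points.

## 2. Conventions and first moments

Fix a closed ball $\Omega$ of positive definite forms and a compact interval $I\subset(0,\infty)$. Write $\mathbb E=\int_\Omega dQ$, and write $Q(\cdot,\cdot)$ for the bilinear form of $Q$. Let $R$ be large and put $\mathbb L=R^{-1}\mathbb Z^3$. We use parameters $L,\Lambda,\Gamma,M$ defined by

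$$\Lambda=L^{C_1},\qquad\Gamma=\Lambda^{C_2},\qquad M=\Gamma^{C_3},\qquad R=M^{C_4},$$

where the $C_i$ are sufficiently large absolute constants. Exponents written $O(1)$ do not depend on the $C_i$. The notation $A\lesssim_XB$ means $A\ll X^{O(1)}B$, and *negligible* means $O(R^{-100})$. The letter $c$ denotes a small positive constant. Put

$$W=L^2,\qquad h=WR^{-3},\qquad\kappa=R^{-0.42},\qquad\sigma=M\kappa .$$

A tuple $(z_i)$ of vectors of $\mathbb L$ is called

* *proper* if $z_i\ne\pm z_j$ for $i\ne j$;
* a *cluster* (at $Q$) if $Q(z_1)\in I$ and $Q(z_i)-Q(z_1)=O(h)$ for all $i$;
* *spread* if $|z_i|\asymp1$ and any three of its vectors have $|\det|\ge1/\Lambda$.

We enlarge $\Omega$, $I$ and the constant in $O(h)$ a bounded number of times without comment. Angles are angles between lines.

The *pencil* $\mathcal P$ of a spread quadruple is the two-dimensional space of forms vanishing at its four vectors. Let $v(z)\in\mathcal P^*$ denote evaluation at $z$. A linear change of variables of distortion $\Lambda^{O(1)}$ takes the four lines to those through $(1,\pm1,\pm1)$. It takes $\mathcal P$ to the span of $X_1^2-X_2^2$ and $X_1^2-X_3^2$. This gives:

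**(T)** For $|z|\asymp1$ we have $|v(z)|\gtrsim_\Lambda\min_i\angle(z,z_i)$. On a spherical cap of radius $\Lambda^{-O(1)}$ about $z_i/|z_i|$, the map $v$ is bi-Lipschitz with constants $\Lambda^{O(1)}$.

In the next lemma only, $1\le W\le R^{1/2}$ and $\Lambda\ge1$ are arbitrary, and $h=WR^{-3}$. Write $A\preceq B$ for $A\ll(W\log R)^{O(1)}B$.

**Lemma 3.** *Let $u\in I$, $\mathcal S=\{z\in\mathbb L:|Q(z)-u|\le h\}$ and $n=|\mathcal S|$. Then:*

1. $\mathbb E\,n^4\preceq1$.
2. *The expected number of proper, non-spread quadruples in $\mathcal S$ is $\preceq\Lambda^{-1}+R^{-1/6}$.*
3. $\mathbb E\big[n\cdot\#\{\text{spread quadruples in }\mathcal S\}\big]\preceq\Lambda^{O(1)}$.

Summing over an $h$-net of values of $u$ gives the corresponding bounds for clusters, multiplied by $R^3$.

*Proof.* We build proper tuples one vector at a time. Two vectors of $\mathcal S$ that are distinct up to sign make an angle $\gg1/R$, so we consider only such vectors.

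Given $z_1,\dots,z_j$, let $V$ be the space of forms vanishing at them, and put
$$d(z)=\max\{|H(z)|:H\in V,\ |H|=1\}.$$
The event $z_1,\dots,z_j\in\mathcal S$ is invariant under translation of $Q$ by $V$. Integrate along a coset $Q_0+V$. Adding a vector $z$ then multiplies the expected count by at most

$$O\Big(\sum_\theta\frac h\theta\,\mathcal N(\theta)\Big).$$

Here $\theta$ runs over dyadic values with $h\le\theta\ll1$, and $\mathcal N(\theta)$ bounds, uniformly in $Q_0$, the number of permitted $z$ with $d(z)+h\asymp\theta$ and $|Q_0(z)-u|\ll\theta$. For $\theta\gg1/R$ we have $\mathcal N(\theta)\ll R^3\theta$, so this range always contributes $\preceq1$.

*First and second vectors.* For $j=0$ we have $d\asymp1$. For $j=1$ we have $d(z)\asymp\angle(z,z_1)$, so the vectors $z_2$ at angle $\asymp s$ from $z_1$ contribute $\preceq s^2$.

*Third vector.* Let $\ell$ be a unit linear form vanishing at $z_1,z_2$. Products of linear forms show that $d(z)\gg|\ell(z)|$ and $d(z)\gg R^{-2}$. If we require $|\det(z_1,z_2,z)|\le\alpha$, then

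$$\mathcal N(\theta)\ll R(1+R\theta)\big(1+R\min(\theta,\alpha/s)\big).$$

The factor is therefore $\preceq R^{-1}+\alpha/s$. Summing over $s$ gives

$$\mathbb E\,\#\{\text{proper triples in }\mathcal S\text{ with }|\det|\le\alpha\}\preceq\alpha+R^{-1}.\tag2$$

*Fourth vector.* Let $\alpha=|\det(z_1,z_2,z_3)|$ and $\theta\le1/R$. We have $d(z)\gg|\ell(z)|\,\angle(z,z_3)$. So the relevant vectors at angle $\asymp t$ from $z_3$ number $O(Rt(1+R\theta/t))$, and $\mathcal N(\theta)\preceq R$.

If $\theta\le R^{-7/3}$, then $Rz$ lies within $O(R^{-1/3})$ of a plane ellipse of size $R$. Projecting to a suitable coordinate plane gives $\mathcal N(\theta)\ll R^{2/3}$. These two bounds show that the factor is always $\preceq R^{2/3}$.

By Cramer's rule, $\alpha z=\sum m_i(z)z_i$ with $m_1(z)=\pm\det(z,z_2,z_3)$, and so on. Some $|m_i(z)|$ is $\gg\alpha$, say the first. Also $|m_2(z)|+|m_3(z)|\gg\alpha\angle(z,z_1)\gg\alpha/R$. Since $m_1m_2,m_1m_3\in V$, we get $d(z)\gg\alpha^2/R$. The factor is thus

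$$\preceq1+\min\big(R^{2/3},R^{-1}\alpha^{-2}\big).$$

The minimum is at most $R^{-1/6}/\alpha$. Combine this with (2), summing over dyadic $\alpha\ge1/R$ and treating $\alpha\le1/R$ as one class. This proves parts 1 and 2.

*Fifth vector.* For a spread quadruple, (T) gives $d(z)\gtrsim_\Lambda1/R$. Since $\mathcal N(\theta)\ll R^2$ for $\theta\le1/R$, part 3 follows. ∎

We need one more genericity condition. For $\omega\in(S^2)^4$, let

$$C=t_1\det(\omega_1,\omega_2,\cdot)\det(\omega_3,\omega_4,\cdot)+t_2\det(\omega_1,\omega_3,\cdot)\det(\omega_2,\omega_4,\cdot),$$

viewed as a symmetric matrix. This parametrizes the pencil when $\omega$ is in general position. Let $\Delta_{ij}(\omega)$ be the discriminant of the binary form $|C\omega_i|^2-|C\omega_j|^2$ in $(t_1,t_2)$, and put $\Delta=\prod_{i<j}\Delta_{ij}$.

At $\omega=(e_1,e_2,e_3,(1,1,1)/\sqrt3)$, the pencil consists of the matrices with zero diagonal and $C_{12}+C_{13}+C_{23}=0$. There $|Ce_1|^2-|Ce_2|^2=C_{13}^2-C_{23}^2$ is nondegenerate. Permuting the vectors shows that no $\Delta_{ij}$ vanishes identically. Hence $\Delta$ is a nonzero analytic function on $(S^2)^4$, and $\{|\Delta|\le t\}$ has measure $O(t^c)$.

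Write $\Delta(z,Q)$ for the value of $\Delta$ at the directions of the vectors $Q^{1/2}z_i$.

**Lemma 4.** *The expected number of spread four-clusters with $|\Delta(z,Q)|\le2/\Lambda$ is $O(R^3W^3\Lambda^{-c})$.*

*Proof.* Let $\tilde z$ be a real quadruple within $O(1/R)$ of $z$. Choose forms $P_j$ of norm $\Lambda^{O(1)}$ with $P_j(\tilde z_i)=\delta_{ij}$. The linear map
$$Q\mapsto\tilde Q=Q+\sum_j\big(Q(z_j)-Q(\tilde z_j)\big)P_j$$
is within $\Lambda^{O(1)}/R$ of the identity, and $\tilde Q(\tilde z_i)=Q(z_i)$.

So the expectation is $\ll R^{12}$ times the volume of the set of real $(z,Q)$ for which $z$ is a cluster with $|\Delta|\ll1/\Lambda$. For each fixed $Q$, polar coordinates bound the volume in $z$ by $O(h^3\Lambda^{-c})$. ∎

## 3. Pairs of nearly parallel triples

**Lemma 5.** *Put $\kappa_1=\kappa/\Gamma$ and $\sigma_1=\sigma/\Gamma$. Consider pairs of three-clusters $(z_i),(z_i')$, the first spread, such that $z_i'=sz_i+O(\kappa_1)$ for some $s=1+O(\sigma_1)$. Their expected number is $\lesssim_\Lambda R^6\sigma_1\kappa_1^6$.*

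*Proof.* Write $\lesssim$ for $\lesssim_\Lambda$. Note that $R^6\sigma_1\kappa_1^6\ge R^3$.

Let $Z$ and $P$ be the matrices with columns $z_i$ and $p_i=z_i'-z_i$, and put $U=Z^{-1}P$. Then $|U|\ll\sigma_1$, and the distance from $U$ to the scalar matrices is $\lesssim\kappa_1$. Define

$$\rho(X)=(|X|^2,X_1X_2,X_1X_3,X_2X_3),\qquad\rho_i=\rho(e_i+Ue_i).$$

Let $\theta_1\ge\theta_2$ be the singular values of $\beta\mapsto\sum\beta_i\rho_i$ on the plane $\sum\beta_i=0$. They are Lipschitz functions of $U$.

In the basis $(z_i)$, the four components of $\rho$ span the forms that take equal values at $z_1,z_2,z_3$. So the set of $Q$ at which both triples are clusters has measure

$$\lesssim\frac{h^4}{(\theta_1+h)(\theta_2+h)}.\tag3$$

Let $b$ be the largest modulus of an off-diagonal entry of $U$. The last three components of $\rho$ give $\theta_1\gg b$. The first gives $|U_{ii}-U_{jj}|\ll\theta_1+b^2$. Hence

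$$\theta_1\asymp\operatorname{dist}(U,\mathbb R\cdot\mathrm{Id}).\tag4$$

We claim that for $t_2\le t_1\ll\sigma_1$,

$$\operatorname{vol}\{U:\ |U|\ll\sigma_1,\ \theta_1\le t_1,\ \theta_2\le t_2\}\ll\sigma_1t_1^5t_2^3.\tag5$$

By (4), once $U_{33}$ is fixed, the other eight entries lie in a box of side $O(t_1)$. Moreover $|\sum\beta_i\rho_i|\ll t_2$ for some $\beta$ in a fixed net of $O(t_1/t_2)$ unit vectors. Two coordinates of $\beta$ have modulus $\gg1$, say $\beta_1,\beta_2$. The derivative of $\sum\beta_i\rho_i$ with respect to $(U_{11},U_{21},U_{31},U_{32})$ is $\operatorname{diag}(2\beta_1,\beta_1,\beta_1,\beta_2)+O(\sigma_1)$. So each $\beta$ accounts for volume $O(\sigma_1t_1^4t_2^4)$, which proves (5).

*Case 1: $\det P\ne0$.* Moving $Z$ by $O(1/R)$ moves $U$ by at most $\eta=\Lambda^{O(1)}\sigma_1/R$. We may therefore replace the sum over $Z$ by $R^9\int dZ$, after thickening any condition on $U$ by $\eta$. For fixed $P$, invariance of Haar measure on $GL_3(\mathbb R)$ gives $dZ\ll|\det U|^{-3}dU$.

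For fixed $U$, the rows of $RP=RZU$ are independent integer vectors in an ellipsoid of volume $O(R^3|\det U|)$. By Blichfeldt's inequality there are $O(R^9|\det U|^3)$ choices of $P$.

Thus the number of $(Z,P)$ with $U$ in a given set is $\ll R^{18}$ times the volume of the $\eta$-neighbourhood of that set. By (3) and (5), summing over dyadic $h\le t_2\le t_1\lesssim\kappa_1$, this case contributes

$$\lesssim R^{18}h^4\sigma_1\big(\kappa_1^4+\eta^5/h\big)\big(\kappa_1^2+\eta^3/h\big)\lesssim R^6\sigma_1\kappa_1^6 .$$

The last step uses $\eta\le\kappa_1$ and $\eta^3/h\lesssim\sigma_1^3\le\kappa_1^2$.

*Case 2: $\det P=0$.* Relabel so that $|p_1|\ge|p_2|\ge|p_3|$. If $p_2=0$, then $(z_1,z_2,z_3,z_1')$ is a cluster that determines the pair. By Lemma 3, such pairs contribute $\lesssim R^3$. So assume $|p_2|\ge1/R$.

A singular matrix $U$ is at distance $\gg|U|$ from the scalars. Hence (4) gives $|p_1|\ll\theta_1\lesssim\kappa_1$.

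Fix $P$ and put $D_i=2Q(z_i,p_i)+Q(p_i)$. Let $\mathcal B(Z)$ be the set of $Q$ at which both triples are clusters. Let $\mathcal B^+(Z)$ be the larger set on which $(z_i)$ is a cluster and

$$|D_i-D_3|\lesssim|p_i|/R\qquad(i=1,2).$$

There is a unit form $H$, taking equal values at the $z_i$, along which some $D_i-D_3$ has derivative $\gtrsim|p_1|$. A line parallel to $H$ that meets $\mathcal B(Z)$ meets it in length $\lesssim h/|p_1|$, and meets $\mathcal B^+(Z)$ in length at least $1/R$. So
$$|\mathcal B(Z)|\lesssim\frac{hR}{|p_1|}\,|\mathcal B^+(Z)|.$$

If $\tilde Z=Z+O(1/R)$, the map $Q\mapsto Q\circ Z\tilde Z^{-1}$ has Jacobian $\asymp1$. It sends $\mathcal B^+(Z)$ into $\mathcal B^+(\tilde Z)$, with a larger implied factor. So we may again replace the sum over $Z$ by an integral.

For fixed $Q$ and $z_3$, each of $z_1,z_2$ lies in the intersection of an ellipsoidal shell of thickness $O(h)$ and a slab of thickness $\lesssim1/R$. By Archimedes' theorem on spherical zones, this intersection has volume $\lesssim h/R$. Therefore

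$$\sum_Z|\mathcal B(Z)|\lesssim\frac{hR}{|p_1|}\,R^9\Big(\frac hR\Big)^2\lesssim\frac1{|RP|}.$$

By Katznelson's bound, the sum over singular $P$ is $\lesssim(R\kappa_1)^5\le R^3$. ∎

## 4. Pairs of nearly parallel quadruples

**Lemma 6.** *Let $F$ be smooth on a ball of radius $M^{-O(1)}$ about $z^*\in\mathbb R^{12}$, with derivatives of each fixed order $\lesssim_M1$. Suppose that $|\nabla F(z^*)|\gtrsim_M1$, and that the Hessian at $z^*$, restricted to $\ker dF(z^*)$, has six eigenvalues of modulus $\gtrsim_M1$. Then, in some ball of radius $M^{-O(1)}$ about $z^*$,*

$$\#\{z\in R^{-1}\mathbb Z^{12}:\ |F(z)-F(z^*)|\le R^{-7/4}\}\lesssim_MR^{41/4}.$$

*Proof.* Solve for a coordinate in which $F$ has the largest partial derivative. The level set becomes the graph of a function $\phi$ of eleven variables, whose Hessian $\phi''$ at the base point has six eigenvalues of modulus $\gtrsim_M1$.

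The polynomial $X\mapsto\det(X^{\mathsf T}\phi''X)$ on $11\times6$ matrices has degree at most two in each entry. Its modulus is $\gtrsim_M1$ at some bounded matrix, hence at some $X$ with entries in $\{0,1,2\}$. Shrink the ball so that $X^{\mathsf T}\phi''X$ varies by much less than its smallest singular value.

Only $O(R^5)$ cosets of $R^{-1}X\mathbb Z^6$ in $R^{-1}\mathbb Z^{11}$ meet the ball. On each coset we must count the $x\in R^{-1}\mathbb Z^6$ with $\operatorname{dist}(R\phi_0(x),\mathbb Z)\lesssim_MR^{-3/4}$, where $\phi_0$ is the restriction of $\phi$ and has nondegenerate Hessian.

Take $J=R^{3/4}M^{-O(1)}$ and a smooth cutoff $\chi\ge0$. The Fejér kernel bounds the count by

$$\ll\frac1J\sum_{|j|\le J}\Big|\sum_x\chi(x)e^{2\pi ijR\phi_0(x)}\Big|.$$

For $j\ne0$, apply Poisson summation. There are $\lesssim_M|j|^6$ frequencies of size $\lesssim_M|j|$, and by stationary phase each contributes $\lesssim_MR^6(R|j|)^{-3}$. The other frequencies contribute $\lesssim_M1$ in total, by integration by parts. The count on each coset is therefore $\lesssim_MR^6/J+R^3J^3\lesssim_MR^{21/4}$. ∎

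**Lemma 7.** *Consider pairs of four-clusters $z,z'$ such that:*

1. *$z$ is spread and $|\Delta(z,Q)|\ge1/(2\Lambda)$;*
2. *$z_i'=(1+e)z_i+O(\Gamma^2\kappa)$ for some real $e$ with $\sigma/\Gamma\ll|e|\ll\sigma$;*
3. *the triangle $v(z_1'),v(z_2'),v(z_3')$, in the dual of the pencil of $z$, has area at least $\kappa^2/\Gamma$.*

*Their expected number is $\lesssim_MR^{29/4}\kappa^{10}$.*

*Proof.* Fix $(z,z')$. The cluster condition on $z$ restricts $Q$ to a set of measure $\lesssim_\Lambda h^3$. Integrating along the pencil and using condition 3, the cluster condition on $z'$ reduces this to $\lesssim_\Gamma h^5\kappa^{-2}$.

There are $O((\sigma R)^{12})$ choices of $p=z'-z$. Fix $p$, and call $z$ *admissible* if $(z,z+p)$ satisfies the hypotheses for some $Q\in\Omega$. It suffices to show that there are $\lesssim_MR^{41/4}$ admissible $z$, because

$$(\sigma R)^{12}\,R^{41/4}\,h^5\kappa^{-2}\lesssim_MR^{29/4}\kappa^{10}.$$

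By a covering argument, it is enough to count in a ball of radius $M^{-O(1)}$ about one admissible point $z^*$.

*The hypersurface.* Take the number $e$ belonging to $z^*$ and put $q_i=p_i/e$. Write $\approx$ for equality up to $O(\Gamma^{O(1)}/M)$, so that $q_i\approx z_i^*$. For a form $A$, set

$$G_i(z,A)=\frac{A(z_i+p_i)-A(z_i)}{2e}=A(z_i,q_i)+\frac e2A(q_i).$$

Consider the seven linear equations in $(Q,D)$:

$$Q(z_i)=1\quad(i\le4),\qquad G_i(z,Q)=D\quad(i\le3).\tag6$$

On the pencil of $z$ we have $G_i=v(z_i')/2e$. So by condition 3, the system is invertible near $z^*$, with inverse of norm $\lesssim_M1$. Let $(Q_z,D_z)$ be its solution and define

$$F(z)=G_4(z,Q_z)-D_z.$$

The derivatives of $F$ are $\lesssim_M1$. If $z$ is admissible with form $Q$, then $F(z)$ and $Q_z-Q/Q(z_1)$ both have size $\lesssim_Mh/\sigma$, and so are $O(R^{-2})$. It remains to verify the hypotheses of Lemma 6.

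*Taylor expansion.* Write $z_i$ for $z_i^*$ from now on, and use $Q_{z^*}$ as the inner product, so that the $z_i$ are unit vectors. By conditions 2 and 3, there are numbers $\beta_i$ with

$$\beta_4=1,\qquad|\beta_i|\lesssim_\Gamma1,\qquad\sum\beta_i=0,\qquad\sum\beta_iv(z_i')=0.$$

The functional $\sum\beta_iG_i(z^*,\cdot)$ vanishes on the pencil. So there are numbers $\alpha_i$ for which

$$\mathcal L(\zeta,A)=\sum_i\big(\alpha_iA(\zeta_i)+\beta_iG_i(\zeta,A)\big)$$

vanishes for all $A$ when $\zeta=z^*$. Since $G_i(z^*,A)\approx A(z_i)$ for bounded $A$, we have $\alpha_i\approx-\beta_i$.

Put $n_i=2\alpha_iz_i+\beta_iq_i\approx-\beta_iz_i$. We have the exact identities

$$\mathcal L(\zeta,Q_\zeta)=F(\zeta)+\sum\alpha_i,\qquad\mathcal L(z^*+x,A)=\sum_i\big(A(x_i,n_i)+\alpha_iA(x_i)\big).$$

So $dF(x)=\sum x_i\cdot n_i$, which has norm $\gg1$. The quadratic Taylor term of $F$ is

$$\Phi(x)=\sum_i\big(\alpha_i|x_i|^2+A_x(x_i,n_i)\big),$$

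where $A_x$ is the derivative of $Q_\zeta$ at $z^*$ in the direction $x$.

*Tangent vectors.* Take bounded vectors $u_i\perp z_i$ and a bounded form $C$ in the pencil. Let $P_j$ be forms of norm $\Lambda^{O(1)}$ with $P_j(z_i)=\delta_{ij}$. We look for $x_i=u_i+t_iz_i$ and $A=C+\sum a_jP_j$ satisfying

$$2z_i\cdot x_i+A(z_i)=0,\qquad q_i\cdot x_i+G_i(z^*,A)=0\qquad(i\le4).$$

Up to coefficients that are $\approx0$, these equations read $2t_i+a_i=0$ and $t_i+a_i=0$. They therefore have a unique solution, linear in $(u,C)$, with $x\approx u$ and $A\approx C$.

Seven of the equations are the linearization of (6) with zero variation of $D$, so $A=A_x$. The eighth says that $dF(x)=0$. We have constructed a bounded linear map $(u,C)\mapsto x$ from $\mathbb R^{10}$ to $\ker dF$, and

$$\Phi(x)\approx-\sum\beta_i\big(|u_i|^2+u_i\cdot Cz_i\big)=-\sum\beta_i\big|u_i+\tfrac12Cz_i\big|^2+\tfrac14\sum\beta_i|Cz_i|^2.\tag7$$

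*Rank.* Since $Cz_i\perp z_i$, the four plane vectors $u_i+\frac12Cz_i$ together with $C$ are coordinates on $\mathbb R^{10}$. Rescale $\beta$ so that $\max|\beta_i|=1$. Then two of the $|\beta_i|$ are at least $1/3$.

If a third is at least $1/\Gamma$, the first sum on the right of (7) supplies six eigenvalues of modulus $\gg1/\Gamma$.

Otherwise $\beta=e_i-e_j+O(1/\Gamma)$ for some $i\ne j$, and the first sum supplies four eigenvalues of modulus $\gg1$. The second sum is $|Cz_i|^2-|Cz_j|^2+O(1/\Gamma)$. By condition 1, it supplies two more of modulus $\gtrsim_\Lambda1$.

The error in (7) is much smaller than these bounds. Hence $\Phi$ restricted to $\ker dF$ has six eigenvalues of modulus $\gtrsim_\Gamma1$, and Lemma 6 applies. ∎

## 5. Proof of Theorem 2

For $w\in C_c^\infty(0,\infty)$ supported in $I$, define

$$S(w;g_2,\dots,g_k)=\sum_{(z_1,\dots,z_k)\text{ proper}}w(Q(z_1))\prod_{i=2}^kg_i\big(R^3(Q(z_i)-Q(z_1))\big).$$

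Fix a real, even Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-1,1]$. For real $f\in C_c^\infty(\mathbb R)$, put

$$f^\flat=f*L^{-1}\varphi(\cdot/L),\qquad f^\sharp=f-f^\flat.$$

The Fourier transform of $f^\sharp$ has $L^1$ norm $O(1)$ and vanishes on $[-1/L,1/L]$.

Below, each $g_i$ is $f_i^\flat$ or $f_i^\sharp$ for a fixed $f_i$. Such a function has bounded derivative, satisfies $\sum_l\sup_{[l,l+1]}|g_i|\ll1$, and has negligible tails outside $[-W,W]$.

### High frequencies

**Proposition 8.** $\ \mathbb E\,|S(w;g_2,g_3,f^\sharp)|\ll R^3/L$.

*Proof.* Cut $g_2,g_3$ off smoothly at scale $W$. By Lemma 3(2), we may restrict the sum to spread quadruples. For a triple $a=(z_1,z_2,z_3)$, let $w_a(Q)$ be the product of the factors involving $w,g_2,g_3$.

*Step 1: classes.* Partition $S^2$ into roughly square pieces of side $\kappa$, and the range of $|z_1|$ into intervals of length $\sigma$. The *class* of $a$ records the pieces containing its three directions and the interval containing $|z_1|$. Put $m=R^3\sigma\kappa^6$, so that there are $O(R^3/m)$ classes.

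Refining both scales by a factor $\Gamma$ divides each class into $\asymp\Gamma^7$ *cells*. Two clusters $a,a'$ in the same class satisfy

$$z_i'=sz_i+O(\kappa),\qquad s=|z_1'|/|z_1|=1+O(\sigma).\tag8$$

In the same cell, they satisfy the hypothesis of Lemma 5.

*Step 2: perturbing the form.* For each class $\mathfrak c$, choose a spread triple in it, and let $V_{\mathfrak c}$ be the three-dimensional space of forms vanishing at that triple. Put $K=1/(\Gamma\kappa)$. Let $\mu_{\mathfrak c}$ be the probability measure on $V_{\mathfrak c}$ obtained by scaling a fixed smooth bump to radius $KR^{-3}$.

By translation invariance of $dQ$, we may evaluate the part of the sum belonging to $\mathfrak c$ at $Q+H$ and average its modulus over $H\sim\mu_{\mathfrak c}$.

For $a\in\mathfrak c$ and $i\le3$ we have $R^3H(z_i)\ll K\kappa=1/\Gamma$. Hence $w_a(Q+H)=w_a(Q)+O(1/\Gamma)$, and by Lemma 3(1) we may replace $w_a(Q+H)$ by $w_a(Q)$. By Lemma 4, we may also drop the quadruples with $|\Delta(z,Q)|<1/\Lambda$. Here and below, counts of clusters at $Q+H$ are estimated by translating $Q$ back, class by class.

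It now suffices to bound

$$\mathbb E\sum_{\mathfrak c}\Big\|\sum_{a\in\mathfrak c}w_a(Q)Z_a\Big\|,\qquad Z_a(H)=\sum_{z_4}f^\sharp\Big(R^3\big((Q+H)(z_4)-(Q+H)(z_1)\big)\Big).\tag9$$

The norm is that of $L^2(\mu_{\mathfrak c})$. The triple $a$ runs over spread clusters at $Q$, and $z_4$ runs over the vectors for which $z=(a,z_4)$ is spread with $|\Delta(z,Q)|\ge1/\Lambda$.

*Step 3: discarding triples.* Let $N_a(H)$ count the $z_4$ for which $(a,z_4)$ is a spread cluster at $Q+H$. Up to negligible terms, $|Z_a|\ll N_a$. Lemma 3(3) gives

$$\mathbb E\sum_a\|N_a\|^2\lesssim_\Lambda R^3.\tag{10}$$

Put $B=\Gamma^{1/10}$. By (10), the triples with $\|N_a\|>B$ contribute $\lesssim_\Lambda R^3/B$ to (9).

Call a cell *overfull* if it contains more than $Bm\Gamma^{-7}$ spread clusters. By Lemma 5, the expected number of these clusters in overfull cells is $\lesssim_\Lambda R^3/B$. By Cauchy–Schwarz and (10), they contribute $\lesssim_\Lambda R^3B^{-1/2}$.

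Discard both kinds of triples. Each class now contains $O(Bm)$ triples. By Cauchy–Schwarz, what remains of (9) is

$$\ll\Big(\frac{R^3}m\;\mathbb E\sum_{\mathfrak c}\sum_{a,a'\in\mathfrak c}|\langle Z_a,Z_{a'}\rangle|\Big)^{1/2}.\tag{11}$$

*Step 4: exceptional terms.* Call $(a,z_4,a')$ *exceptional* if $|s-1|\le\sigma/\Gamma$ in (8), or if condition 3 of Lemma 7 fails.

Fix $(a,z_4)$. The points $v(z_i')$, $i\le3$, lie in a disc of radius $O(\kappa)$, and the cell of $a'$ determines them up to $O(\kappa/\Gamma)$. Among triples of points in this disc, those spanning area $O(\kappa^2/\Gamma)$ have relative measure $O(1/\Gamma)$. By (T), the exceptional $a'$ therefore occupy a proportion $\lesssim_\Lambda1/\Gamma$ of the cells. No remaining cell is overfull, so there are $\lesssim_\Lambda Bm/\Gamma$ exceptional $a'$.

Let $Z_{a,a'}$ be the part of the sum $Z_a$ for which $(a,z_4,a')$ is exceptional. Up to negligible terms,

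$$\sum_{a'}|Z_{a,a'}(H)|^2\lesssim_\Lambda N_a(H)^2\,Bm/\Gamma .$$

Since $\|N_a\|,\|N_{a'}\|\le B$, Cauchy–Schwarz in $a'$ gives

$$\sum_{a,a'\in\mathfrak c}\|Z_{a,a'}\|\,\|Z_{a'}\|\lesssim_\Lambda B^4m^2\Gamma^{-1/2}=m^2\Gamma^{-1/10}.$$

So the exceptional terms contribute $\lesssim_\Lambda R^3\Gamma^{-1/20}$ to (11).

*Step 5: the other terms.* Expand $\langle Z_a-Z_{a,a'},Z_{a'}\rangle$ as a sum over $(z_4,z_4')$. Let $\nu\in V_{\mathfrak c}^*$ be the functional $H\mapsto H(z_4)-H(z_1)$, and define $\nu'$ similarly.

By Fourier inversion, each term is an integral over $|\tau|,|\tau'|\ge1/L$ of a function with $L^1$ norm $O(1)$, multiplied by a fixed Schwartz function of $K(\tau\nu+\tau'\nu')$. The term is therefore negligible unless

$$\operatorname{dist}(\nu,\mathbb R\nu')\le L^2/K=W\Gamma\kappa.\tag{12}$$

Let $(b_1,b_2,b_3)$ be the coordinates of $z_4$ in the basis given by the chosen triple of $\mathfrak c$. Spreadness gives $\Lambda^{-O(1)}\le|b_i|\le\Lambda^{O(1)}$. In the corresponding coordinates on $V_{\mathfrak c}^*$,

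$$\nu=b_1b_2b_3\,(b_1^{-1},b_2^{-1},b_3^{-1})+O(\Lambda^{O(1)}\kappa).$$

So (12) forces $\angle(z_4,z_4')\le\Gamma^2\kappa$.

Bound the surviving terms by their absolute values. Only pairs that are both clusters at $Q+H$ matter. After changing the sign of $z_4'$ if necessary, they satisfy all the hypotheses of Lemma 7 at $Q+H$. Their contribution to (11) is

$$\lesssim_M\big(\kappa^{-7}R^{29/4}\kappa^{10}\big)^{1/2}=R^{2.995}.$$

By the choice of parameters, every error above is $O(R^3/L)$. ∎

### Low frequencies

Put $\varrho=2\pi/\sqrt{\det Q}$. The values $R^3Q(z)$, $z\in\mathbb L$, have mean density $\varrho\sqrt u$ near $R^3u$.

**Proposition 9.** *For $k=1,2,3$,*

$$\mathbb E\,\Big|S(w;g_2,\dots,g_k,f^\flat)-\varrho\Big(\int f\Big)S(\sqrt u\,w;g_2,\dots,g_k)\Big|\ll R^3L^{-c}.$$

*Proof.* For integers $l\in R^3I$, let $n_l=\#\{z\in\mathbb L:R^3Q(z)\in[l,l+1)\}$ and

$$X_l=\sup_{t\in[l,l+1]}\Big|\sum_zf^\flat(R^3Q(z)-t)-\varrho\sqrt{t/R^3}\int f\Big|.$$

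Let $\|\cdot\|_p$ be the $L^p$ norm for $Q\in\Omega$ and uniformly distributed $l$. Apply Lemma 3 with $W=1$ and with $\Lambda$ a small power of $B=L^{1/4}$. It gives

$$\|n\|_4\ll(\log R)^{O(1)},\qquad\|n1_{n>B}\|_4\ll L^{-c}.$$

For the second bound, note that $n^4$ is at most a constant times the number of proper quadruples when $n>B$. Use part 2 for the non-spread quadruples, and part 3 with $1_{n>B}\le n/B$ for the spread ones.

For each fixed determinant, Lebesgue measure on $\Omega$ is dominated by a multiple of the invariant measure on lattices. Also $f^\flat$ and its derivative have squared $L^2$ norm $O(1/L)$. The Siegel–Rogers bound and Sobolev's inequality on $[l,l+1]$ therefore give $\|X\|_2^2\ll1/L$.

Moreover, $X_l\ll1+\sum_{|j|\le2W}c_jn_{l+j}$ with $c_j\ge0$ and $\sum c_j\ll1$. Splitting $n$ at height $B$ gives

$$\|X\|_4^4\ll B^2\|X\|_2^2+\|n1_{n>B}\|_4^4\ll L^{-c}.$$

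Since $f^\flat\ll1/L$, dropping the requirement that the last vector differ from the others up to sign costs $O(R^3L^{-c})$. By the inequalities of Hölder and Minkowski, the remaining error is $\ll R^3\|n\|_4^k\|X\|_4$. ∎

### Conclusion

Let $2\le k\le4$, and expand $S(w;f_2,\dots,f_k)$ using $f_i=f_i^\flat+f_i^\sharp$.

Consider a term containing some $f_i^\sharp$. If $k<4$, read Proposition 9 backwards to append factors $f^\flat$ with $\int f=1$. Proposition 8 then shows that the term has $L^1(\Omega)$ norm $O(R^3L^{-c})$.

The remaining term is evaluated by repeated use of Proposition 9, followed by a Riemann sum for $S(w)$. We obtain

$$\mathbb E\,\Big|R^{-3}S(w;f_2,\dots,f_k)-\int w(u)(\varrho\sqrt u)^k\,du\,\prod_{i=2}^k\int f_i\Big|\ll R^{-c}.$$

This is summable along $R=2^n$. Take countably many balls $\Omega$ and a countable dense family of test functions. It follows that for almost every $Q$ the correlation measures converge vaguely along this sequence.

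Each tuple of distinct levels corresponds to $2^k$ proper tuples of vectors. If $Q(z_1)=u$ and $R^3(Q(z_i)-Q(z_1))=t_i$ is bounded, the corresponding levels satisfy

$$x_{j_1}=R^3\mathcal U(u),\qquad x_{j_i}-x_{j_1}=\tfrac12\varrho\sqrt u\,t_i+o(1).$$

Also $\mathcal U'(u)=\frac12\varrho\sqrt u$. Hence the points $(x_{j_1}/R^3,(x_{j_i}-x_{j_1})_i)$, each with weight $R^{-3}$, converge vaguely to Lebesgue measure on $(0,\infty)\times\mathbb R^{k-1}$.

By monotonicity in the endpoints, this gives the asymptotic for $x_{j_1}\in[T,2T]$ uniformly in $R^3\le T\le8R^3$, and so for all $T\to\infty$. Summing over dyadic ranges proves Theorem 2. ∎

## 6. Proof of Theorem 1

Fix a form $Q$ with multiplicities two that satisfies Theorem 2, and fix $\gamma$. We may assume that $\varepsilon$ is small. We count the indices $j$ with $x_j\in[T,2T]$, letting $T\to\infty$ with $\varepsilon$ fixed. Implied constants are absolute once $T$ is large. Recall that $y_j<x_j<y_{j+1}$.

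### The spectral equation

Let $J=[T/2,3T]$ and

$$G(z)=\sum_{x_i\in J}\frac1{x_i-z}.$$

Let $y=\mathcal U(\lambda)\in[0.9T,2.1T]$, so that $\mathcal U'(\lambda)\asymp T/\lambda\to\infty$. For $x_i\in J$, Taylor's formula gives

$$\frac1{\mathcal U'(\lambda)(E_i-\lambda)}=\frac1{x_i-y}+O(1/T).$$

By Weyl's law, each of the sums

$$\sum_{x_i<T/2}\frac1{\lambda-E_i},\qquad\sum_{x_i\le3T}\frac{E_i}{E_i^2+1},\qquad\sum_{x_i>3T}\Big|\frac1{E_i-\lambda}-\frac{E_i}{E_i^2+1}\Big|$$

is $O(T/\lambda)$. Dividing (1) by $2\,\mathcal U'(\lambda)$, we find

$$G(y_j)=O(1),\qquad G(y_{j+1})=O(1).\tag{13}$$

### Distant levels

Put $Y=\varepsilon^{-6}$ and $G_0(z)=\int_Jdt/(t-z)$. By Cauchy's theorem, $(G-G_0)^2$ has integral zero along $\operatorname{Im}z=Y$. So the real and imaginary parts of $G-G_0$ have equal $L^2$ norms on that line.

The imaginary part is $\pi P_Y*(\sum_{x_i\in J}\delta_{x_i}-1_J)$, where $P_Y$ is the Poisson kernel. Expanding the square and using the pair correlation gives

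$$\int_{\mathbb R}|G-G_0|^2(t+\mathrm iY)\,dt=2\pi^2|J|P_{2Y}(0)+o(T)\ll T/Y.$$

The tails of the kernel are controlled by the bound

$$\sum_{l\le3T}\#\{i:x_i\in[l,l+1)\}^2\ll T,\tag{14}$$

which also follows from the pair correlation.

We have $G_0(t+\mathrm iY)=O(1)$ for $t\in[T-1,2T+1]$. So all but $O(T/Y)$ of the unit intervals $[l,l+1)$ in this range contain a point $t$ with $G(t+\mathrm iY)=O(1)$. By (14) and Cauchy–Schwarz, the other intervals contain only $O(\varepsilon^3T)$ levels.

Suppose that $x_j$ lies in an interval containing such a $t$, and that $|y-x_j|\le1$. A termwise comparison with $G(t+\mathrm iY)$ gives

$$\Big|\sum_{x_i\in J,\ |x_i-x_j|>Y}\frac1{x_i-y}\Big|\ll|G(t+\mathrm iY)|+\operatorname{Im}G(t+\mathrm iY)\ll1.\tag{15}$$

### Good indices

Put $r=\varepsilon^{3/4}$ and $d_i=|x_i-x_j|$, and define

$$m_j=\#\{i\ne j:d_i\le r\},\qquad A_j=\sum_{r<d_i\le Y}d_i^{-1},\qquad B_j=\sum_{r<d_i\le Y}d_i^{-2}.$$

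Call $j$ *good* if all of the following hold:

* the bound (15) holds;
* $m_j\le2$;
* $B_j\le\varepsilon^{-2}$;
* if another level lies within $3\varepsilon$ of $x_j$, then $A_j\le\varepsilon^{-11/12}$.

The correlations of order at most four give

$$\sum_jm_j(m_j-1)(m_j-2)\ll r^3T,\qquad\sum_jB_j^3\ll r^{-5}T,\tag{16}$$

$$\sum_j\#\{i\ne j:d_i\le3\varepsilon\}\,A_j^2\ll\varepsilon\big(r^{-1}+\log^2(Y/r)\big)T\ll\varepsilon^{1/4}T.$$

By Markov's inequality, the number of indices that are not good is

$$\ll\big(\varepsilon^3+\varepsilon^{9/4}+\varepsilon^{6-15/4}+\varepsilon^{1/4+11/6}\big)T\ll\varepsilon^{25/12}T.$$

### A small gap needs three close levels

Let $j$ be good and suppose that $s=y_{j+1}-y_j\le\varepsilon$. By (13),

$$\sum_{x_i\in J}\frac{s}{(x_i-y_j)(x_i-y_{j+1})}=O(1).$$

The term $i=j$ is at most $-4/\varepsilon$. The terms with $r<d_i\le Y$ total at most $2\varepsilon B_j\le2/\varepsilon$. Those with $d_i>Y$ total $O(1)$, by (15). If no other level lay within $3\varepsilon$ of $x_j$, the at most two remaining terms would total at most $1/\varepsilon$, a contradiction.

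So such a level exists, and $A_j\le\varepsilon^{-11/12}$. Put $G_j(y)=\sum_{d_i\le r}(x_i-y)^{-1}$. Then (13) and (15) give

$$G_j(y_j),\ G_j(y_{j+1})=O(\varepsilon^{-11/12}).\tag{17}$$

In $G_j(y_j)$, the terms with $i\ge j$ are positive and total at least $1/\varepsilon$. They must be balanced by a level to the left of $x_j$. In the same way, $G_j(y_{j+1})$ requires a level to the right. Since $m_j\le2$, there is exactly one on each side. Then (17) forces

$$a:=x_j-x_{j-1}\le3\varepsilon,\qquad b:=x_{j+1}-x_j\le3\varepsilon .$$

### The size of the gap

Conversely, let $j$ be good with $a,b\le3\varepsilon$. Then (17) holds again, and $G_j'\ge(3\varepsilon)^{-2}$ on $(x_{j-1},x_j)$ and on $(x_j,x_{j+1})$. So $y_j$ and $y_{j+1}$ lie within $O(\varepsilon^{13/12})$ of the two zeros of $G_j$.

After translation by $x_j$, these zeros are the critical points of $y(y+a)(y-b)$. Therefore

$$y_{j+1}-y_j=q(a,b)+O(\varepsilon^{13/12}),\qquad q(a,b)=\tfrac23\sqrt{a^2+ab+b^2}.$$

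Among good $j$, the number of gaps of size at most $\varepsilon$ thus lies between the two counts of triples $x_i<x_j<x_{i'}$ satisfying

$$q(x_j-x_i,\,x_{i'}-x_j)\le\varepsilon\pm O(\varepsilon^{13/12}).$$

We may drop the requirement that $j$ be good in these counts, at a cost of $O(\varepsilon^{25/12}T)$. Indeed, an index with $m_j\le2$ contributes at most one triple. By (16), the indices with $m_j\ge3$ contribute $O(r^3T)$ in total.

The region $\{a,b>0:q(a,b)\le t\}$ is one sixth, by area, of an ellipse of area $\frac{2\pi}{\sqrt3}(\frac{3t}2)^2$. Its area is therefore $\frac{\pi\sqrt3}4t^2$. The triple correlation now gives

$$\#\{j:\ x_j\in[T,2T],\ y_{j+1}-y_j\le\varepsilon\}=\Big(\frac{\pi\sqrt3}4\varepsilon^2+O(\varepsilon^{25/12})+o(1)\Big)T.$$

Summing over dyadic ranges and using $x_N\sim N$ proves Theorem 1. ∎
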